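\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{question}{Question}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newcommand{\bin}{\beta_{\rm in}}
\newcommand{\bout}{\beta_{\rm out}}
\newcommand{\Orad}{\Omega_{\rm rad}}
\newcommand{\Otan}{\Omega_{\rm tan}}

\begin{document}

\title{The Calabi--Yau equation on almost-complex four-manifolds, away from a finite set}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Background}

Let $X$ be a compact connected $4$-manifold with an almost-complex structure $J$. A $2$-form splits as $\alpha=\alpha^{1,1}+\alpha^{\perp}$ into parts which are invariant and anti-invariant under $J$. We write $\alpha\geq 0$ if $\alpha(v,Jv)\geq 0$ for all $v$; this involves only $\alpha^{1,1}$. A closed form {\it tames} $J$ if it is strictly positive, and is {\it compatible} with $J$ if also $\alpha^{\perp}=0$. Given a smooth volume form $\sigma$, the Calabi--Yau equation asks for a compatible form $\omega$ with
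\begin{equation}\label{eq:CY} \omega^{2}=\sigma. \end{equation}
On a K\"ahler surface it was solved by Yau \cite{Y}. For general $J$, Donaldson \cite[Proposition 1]{D} showed that if $[\omega]$ is confined to a maximal positive subspace of $H^{2}(X;{\bf R})$, then solutions are unique and persist under small changes of the data. His Conjecture 1 asserts that solutions in the class of a taming form satisfy $C^{\infty}$ {\it a priori} bounds. When $b^{2}_{+}=1$ this would give Yau's theorem for every tamed $J$. We recall some of the progress that has been made.
\begin{itemize}
\item Weinkove \cite{W} proved the estimates when the Nijenhuis tensor is small.
\item Tosatti, Weinkove and Yau \cite{TWY} reduced them to an integral bound on a scalar potential, and proved them under a positive curvature hypothesis. See also \cite{GP}.
\item The equation has been solved for symmetric data on the Kodaira--Thurston manifold \cite{TW}, \cite{BFV}.
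\item Two of the intended applications have been obtained by other routes. A tamed $J$ always has a compatible form \cite{O1}, and a positive triple of closed forms can be deformed to a hyperk\"ahler one \cite{O2}.
\end{itemize}
A general solvability theorem is announced in the preprint \cite{WZZZ}. We have not verified it, we make no use of it, and we treat the conjecture as open.

In this article we solve (\ref{eq:CY}) with no assumption of smallness, curvature or symmetry, and for any $b^{2}_{+}$. The price is a finite number of singular points.

\begin{thm}
Let $J$ be an almost-complex structure on $X$ which is tamed by a symplectic form, and let $\sigma$ be any smooth positive volume form. Then there are a finite set $S\subset X$ and a smooth symplectic form $\omega$ on $X\setminus S$, compatible with $J$, such that $\omega^{2}=\sigma$. The form $\omega$ is integrable and defines a closed current on $X$.
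\end{thm}

By \cite[Theorem 1.1]{O1} there is a compatible form $\Omega$, and we can scale it so that $\Omega^{2}>\sigma$. Thus Theorem 1 follows from the next result, which includes the {\it a priori} estimates and does not depend on \cite{O1}.

\begin{thm}
Let $\Omega$ be a symplectic form compatible with $J$ and let $0<\delta<1/2$. There is a constant $C$ and, for each sufficiently small $r>0$, a set $S$ of at most $Cr^{-4}$ points, such that the following hold for every smooth $\sigma$ with $\delta\,\Omega^{2}\leq\sigma\leq(1-\delta)\,\Omega^{2}$.
\begin{enumerate}
\item For each small $\eta>0$ there is a compatible symplectic form $\omega_{\eta}$ on $X$ with $\omega_{\eta}^{2}=\sigma$ outside the $\eta$-neighbourhood of $S$. Its cohomology class is within $Cr$ of $[\Omega]$, and equals $[\Omega]$ if $b^{2}_{+}=1$.
\item On each compact subset of $X\setminus S$ the $\omega_{\eta}$ satisfy $C^{k}$ bounds, for all $k$. These are independent of $\eta$, and each involves only finitely many derivatives of $\sigma$.
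\item Along a sequence $\eta\rightarrow 0$ the $\omega_{\eta}$ converge, in $L^{1}(X)$ and smoothly on $X\setminus S$, to a solution of (\ref{eq:CY}) on $X\setminus S$.
\end{enumerate}
\end{thm}

The idea is to put the surplus volume $\Omega^{2}-\sigma$ into point masses, spaced at distances of order $r$. Concentration of volume in the Monge--Amp\`ere equation goes back to Demailly \cite{De}. The use of many small bubbles to solve a problem which is not perturbative is in the spirit of Taubes \cite{T} and of \cite{D2}. Our solution is far from $\Omega$ at typical points, but close to it on average. It differs from $\Omega+dd^{c}\Phi$, for a potential $\Phi$, by a small harmonic form and an exact form $d\beta$. To carry out the second-order estimate in the presence of the poles, the short-range part of $\beta$ has to be $o(r)$, whereas the natural bound for $\Phi$ is only $O(r)$. We gain a factor $\log(1/r)$ from a cancellation in the operator which produces $\beta$.

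\section{Potentials for compatible forms}

We scale so that $\int_{X}\Omega^{2}=1$ and use the metric $g$ defined by $\Omega$ and $J$. We identify $4$-forms with functions by dividing by $\Omega^{2}$, and integrate functions against $\Omega^{2}$. Constants $C$, and the meaning of ``$r$ is small'', depend only on $\Omega,J,\delta$ unless we say otherwise. We fix a smooth cut-off function $\zeta$ with values in $[0,1]$, equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$.

Put $d^{c}f=-\frac14 df\circ J$. Then
$$ dd^{c}f\wedge\Omega=\tfrac18\Delta f,\qquad df\wedge d^{c}f\wedge\Omega=\tfrac18|df|^{2}. $$
The form $(dd^{c}f)^{\perp}$ is a constant multiple of $df(JN(\cdot,\cdot))$, where $N$ is the Nijenhuis tensor. If $\alpha\geq0$ has type $(1,1)$ and $\beta$ is a $1$-form, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:CS}
|df\wedge\beta\wedge\alpha|\leq C|\beta|\,(\alpha\wedge\Omega)^{1/2}(df\wedge d^{c}f\wedge\alpha)^{1/2}.
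\end{equation}

Let $\tau$ be the squared distance from a point and let $V=\frac12\nabla\tau$. Then $d^{c}\tau=\frac12 i_{V}\Omega$, so near the point $dd^{c}\tau=\frac12L_{V}\Omega=\Omega+\frac12\nabla_{V}\Omega+O(\tau)$. The term $\nabla_{V}\Omega$ is anti-invariant. Write $\Omega=\Orad+\Otan$, where $\Orad=d\tau\wedge d^{c}\tau/\tau$. These are non-negative forms of square zero. For a function $f(\tau)$, with $P=\tau f'$, we get
\begin{equation}\label{eq:radial}
(dd^{c}f)^{1,1}=P'\,\Orad+\frac{P}{\tau}\,\Otan+O(|P|).
\end{equation}

Let ${\cal H}^{+}$ be the space of self-dual harmonic forms; it contains $\Omega$. From now on $\omega$ denotes a compatible form on $X$ with $[\omega]\in{\cal H}^{+}$ and $\int\omega^{2}=1$. Define $u>0$, a number $c$, and a function $\Phi$ (up to a constant) by
$$ u=\omega\wedge\Omega,\qquad 1+c=\int u,\qquad \tfrac18\Delta\Phi=u-1-c. $$
This is one of the potentials used in \cite{W}. The closed form $\theta=\omega-(1+c)\Omega-dd^{c}\Phi$ has $\theta\wedge\Omega=0$, so its self-dual part is $\theta^{+}=-(dd^{c}\Phi)^{\perp}$. By Hodge theory $\theta=h+d\beta$. Here $h$ is the projection of $\theta^{+}$ to ${\cal H}^{+}$ and $\beta=2Gd^{*}\theta^{+}$, where $G$ is the Green's operator. We have $\int h\wedge\Omega=0$, so $(1+c)^{2}+\int h^{2}=1$. Putting $H=c\,\Omega+h$, we have $[\omega]=[\Omega+H]$ and
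\begin{equation}\label{eq:H}
-1<c\leq0,\qquad 2c+\int H^{2}=0,\qquad |H|\leq C\Vert\Phi\Vert_{L^{1}}.
\end{equation}
If $b^{2}_{+}=1$ then $H=0$.

The map $u\mapsto\beta$ is a classical pseudodifferential operator of order $-2$ which annihilates constants. Its principal symbol at $x$ is a constant multiple of $p_{x}(\xi)/|\xi|^{4}$, where
$$ p_{x}(\xi)=g(\xi,JN(\xi,\cdot))\in T^{*}_{x}X. $$
The identity $N(J\xi,\cdot)=-JN(\xi,\cdot)$ gives $p_{x}(J\xi)=-p_{x}(\xi)$. So each component of $p_{x}$ is the real part of a {\it holomorphic} quadratic polynomial. In particular it is harmonic, and the Fourier transform of $p_{x}(\xi)/|\xi|^{4}$ is a multiple of $p_{x}(z)/|z|^{4}$. The kernel $K(x,y)$ of the operator therefore satisfies
\begin{equation}\label{eq:kernel}
K(x,y)={\rm const.}\,\frac{p_{x}(z)}{|z|^{4}}+O(|z|^{-1}),\qquad |\nabla^{j}K(x,y)|\leq C_{j}\,d(x,y)^{-2-j},
\end{equation}
where $z$ denotes the normal coordinates of $y$ about $x$. Given a small $s>0$, put $K_{\rm in}=\zeta(d(x,y)^{2}/s^{2})K$ and $K_{\rm out}=K-K_{\rm in}$. Applying these two kernels to $u-1-c$, we write $\beta=\bin+\bout$. We also define
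$$ \nu(x,t)=t^{-2}\int_{B(x,t)}u. $$
If we estimated $\bin$ using only the size of $K$ we would get a sum of the $\nu(x,t)$ over all dyadic scales $t\leq s$. The point of the next lemma is that one scale suffices.

\begin{lem}
There is a $t_{0}>0$, depending only on $\Omega$ and $J$, such that $\nu(x,t)\leq C\nu(x,s)$ whenever $t\leq s\leq t_{0}$, and
$$ |\bin(x)|\leq C\left(\nu(x,s)+s^{2}\right). $$
\end{lem}

The first assertion is Lelong's monotonicity. Let $\tau$ be the squared distance from $x$ and $B_{t}=B(x,t)$. Two applications of Stokes' theorem give
$$ \int_{B_{t}}dd^{c}\log\tau\wedge\omega=\int_{\partial B_{t}}d^{c}\log\tau\wedge\omega=t^{-2}\int_{B_{t}}dd^{c}\tau\wedge\omega. $$
By (\ref{eq:radial}) this says that
\begin{equation}\label{eq:Lelong}
\int_{B_{t}}\tau^{-1}\Otan\wedge\omega=(1+O(t^{2}))\,\nu(x,t),
\end{equation}
and the left side increases with $t$. Summing over dyadic annuli, it follows that
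\begin{equation}\label{eq:lower}
\int_{B_{s}}(\tau^{-1/2}+s^{-2})\,u\leq C\nu(x,s).
\end{equation}

For the second assertion, the constant $1+c$ contributes $O(s^{2})$ to $\bin(x)$, and the remainder in (\ref{eq:kernel}) is covered by (\ref{eq:lower}). It remains to bound $\int kQu$, where $k(\tau)=\tau^{-2}\zeta(\tau/s^{2})$ and $Q(z)$ is a quadratic polynomial, holomorphic for $J_{x}$, with bounded coefficients. Consider the $(1,0)$-form $\alpha=ikQ\,\partial\tau$. We have $\overline{\partial}Q=O(\tau)$ and $\tau k'=-2k+O(s^{-4})$. So on $B_{s}$
\begin{align*}
(d\alpha)^{1,1}&=-2Q\,(k\,\Omega+\tau k'\,\Orad)+O(\tau^{-1/2})\\
&=2kQ\,\Omega-4kQ\,\Otan+O(\tau^{-1/2}+s^{-2}).
\end{align*}
Now $\int d\alpha\wedge\omega=0$, since $\omega$ is closed and $\alpha=O(\tau^{-1/2})$. Only the $(1,1)$ part of $d\alpha$ enters this integral. As $|kQ|\leq C\tau^{-1}$, we deduce from (\ref{eq:Lelong}) and (\ref{eq:lower}) that $|\int kQu|\leq C\nu(x,s)$. This proves the lemma.

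\

For the rest of the article we take $s=r^{2/3}$ and write $\ell=\log(1/r)$.

\begin{lem}
Suppose that the average of $|\Phi|$ over every ball of radius at least $r$ is at most $C_{1}r$. Then for small $r$, with $C$ depending also on $C_{1}$,
$$ |H|\leq Cr,\qquad |\bout|\leq Cr\ell,\qquad |d\bout|\leq Cr^{1/3},\qquad |\bin|\leq Cr/\ell. $$
\end{lem}

The first bound comes from (\ref{eq:H}). Next, $\bout(x)=\frac18\int\Delta_{y}K_{\rm out}(x,y)\Phi(y)$. This kernel vanishes for $d(x,y)\leq s/2$. It is $O(d(x,y)^{-4})$, and its $x$-derivative is $O(d(x,y)^{-5})$. Summing over dyadic annuli gives $|\bout|\leq Cr\ell$ and $|d\bout|\leq Cr/s$.

For the last bound fix $x$ and put $k=\tau^{-1}\zeta(\tau/4r)(1-\zeta(\tau/s^{2}))$. This is equal to $\tau^{-1}$ at distances between $s$ and $\sqrt r$. By Lemma 1
$$ \int ku\ \geq\ \nu(x,\sqrt r)-\nu(x,s)+2\int_{s}^{\sqrt r}\nu(x,t)\,\frac{dt}{t}\ \geq\ (C^{-1}\ell-1)\,\nu(x,s). $$
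On the other hand $\int ku=(1+c)\int k+\frac18\int\Phi\,\Delta k$, and $\int k\leq Cr$. Since $\Delta\tau^{-1}=O(\tau^{-1})$, the function $\Delta k$ is bounded by $Cs^{-4}$ on $B(x,s)$ and by $Cr^{-2}$ on the rest of $B(x,2\sqrt r)$, and it vanishes elsewhere. So $\int ku\leq Cr$. Hence $\nu(x,s)\leq Cr/\ell$, and Lemma 1 finishes the proof.

\section{The choice of the points}

Fix a smooth triangulation of $X$. Subdividing each simplex regularly we obtain, for each small $r$, a partition into cells $D$ of diameter at most $r$. After rescaling by $1/r$, the cells form a precompact family of smooth Riemannian simplices. In particular they satisfy a Poincar\'e inequality $\int_{D}|f-f_{D}|\leq Cr\int_{D}|df|$, where $f_{D}$ is the average.

By Vitali's covering theorem, all but an arbitrarily small proportion of a Riemannian simplex can be covered by finitely many disjoint closed balls in its interior. This property persists under small changes of metric. A Euclidean ball of radius $R$ has $\Omega^{2}$-volume $\pi^{2}R^{4}$. So by compactness there is a $\kappa>0$, independent of the small number $r$, and there are disjoint balls $B_{i}=B(p_{i},R_{i})$, each inside a cell, with $\kappa r\leq R_{i}\leq r$ and
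$$ (1-\delta/2)\int_{D}\Omega^{2}\ \leq\ \sum_{p_{i}\in D}\pi^{2}R_{i}^{4}\ \leq\ 2\int_{D}\Omega^{2} $$
for every $D$. We let $S$ be the set of centres $p_{i}$. It does not depend on $\sigma$.

Given $\sigma$ as in Theorem 2, define $a_{D}>0$ and weights $\gamma_{i}=a_{D}R_{i}^{2}$, for $p_{i}\in D$, by
\begin{equation}\label{eq:weights}
\sum_{p_{i}\in D}\pi^{2}\gamma_{i}^{2}=\int_{D}(\Omega^{2}-\sigma).
\end{equation}
Then $\delta/2\leq a_{D}^{2}\leq(1-\delta)/(1-\delta/2)$. So we can fix $\epsilon>0$ and then $M\geq1$, independent of $r$ and $\sigma$, such that
\begin{equation}\label{eq:M}
(1+\epsilon)^{2}a_{D}\leq1-2\epsilon,\qquad 8\epsilon A\gamma_{i}\geq60,\qquad\mbox{where } A=Mr^{-2}.
\end{equation}

Choose a smooth non-increasing function $\varpi$ on $[0,\infty)$, equal to $1$ near $0$ and supported in $[0,1)$, with $\varpi'\geq-(1+\epsilon)$. Choose a smooth non-decreasing $\lambda$ with $\lambda(y)=y$ for $y\leq1/2$ and $\lambda(y)=1$ for $y\geq1$. Let $\eta_{0}\leq\kappa r$ be a fixed multiple of $r$, so small that $\varpi(\tau/R_{i}^{2})=1$ for $\tau\leq\eta_{0}^{2}$. On $B_{i}$, with $\tau$ the squared distance from $p_{i}$ and $0<\eta\leq\eta_{0}$, put
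$$ P(\tau)=\gamma_{i}\,\varpi(\tau/R_{i}^{2})\,\lambda(\tau/\eta^{2}),\qquad \psi_{\eta}=-\int_{\tau}^{\infty}P(y)\,\frac{dy}{y}. $$
Extending by zero gives a smooth function $\psi_{\eta}$ on $X$. Omitting the factor $\lambda$ gives a function $\psi_{0}\leq\psi_{\eta}\leq0$, which equals $\gamma_{i}\log\tau$ plus a constant near $p_{i}$.

On $B(p_{i},\eta)$ the function $PP'/\tau$ is $\gamma_{i}^{2}\eta^{-4}$ times a fixed non-negative bump function of $\tau/\eta^{2}$. Its integral is $\pi^{2}\gamma_{i}^{2}(1+O(\eta^{2}))$. Let $\mu_{i}$ be the multiple of this bump which has integral exactly $\pi^{2}\gamma_{i}^{2}$, and put
$$ \sigma_{\eta}=\sigma+\sum_{i}\mu_{i}. $$
We will use the continuity method along a path of volume forms $\sigma'$. The path first runs linearly from $\Omega^{2}$ to $\sigma_{\eta_{0}}$, and then through the $\sigma_{\eta}$ as $\eta$ decreases to $0$. On the first part we set $\eta=\eta_{0}$. Every $\sigma'$ on the path has $\sigma'\geq\delta$, and by (\ref{eq:weights}) it has the same integral as $\Omega^{2}$ over each cell. To $\sigma'$ we associate
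$$ \chi=\Omega+dd^{c}\psi_{\eta},\qquad W=1+r(\rho^{2}+\eta^{2})^{-1/2}, $$
where $\rho$ is the distance to $S$.

\begin{lem}
For small $r$, all $\sigma'$ on the path, and all smooth functions $f$:
\begin{enumerate}
\item $\chi\geq\epsilon\Omega$, and $\Omega+(1+\epsilon)dd^{c}\psi_{0}\geq\epsilon\Omega$ on $X\setminus S$;
\item $|\chi^{1,1}|\leq CW^{2}$ and $|\chi^{\perp}|+|d\psi_{\eta}|\leq CrW$, and the average of $|\psi_{\eta}|$ over any ball of radius at least $r$ is at most $Cr^{2}$;
\item $|\int f\,(\sigma'-\chi^{2})|\leq Cr\int W|df|$;
\item $\int W^{3}f^{2}\leq C\int f^{2}+Cr^{2}\int df\wedge d^{c}f\wedge\chi$.
\end{enumerate}
\end{lem}

By (\ref{eq:radial}), on $B_{i}$ we have
\begin{equation}\label{eq:chi}
\chi^{1,1}=(1+P')\,\Orad+(1+P/\tau)\,\Otan+O(r^{2}).
\end{equation}
Since $P\geq0$ and $P'\geq-(1+\epsilon)a_{D}$, with or without the factor $\lambda$, the first item follows from (\ref{eq:M}). For the second we use $P/\tau+|P'|\leq CW^{2}$ and $|\chi^{\perp}|\leq C|d\psi_{\eta}|=2CP/\sqrt\tau$. Also $|\psi_{\eta}|\leq Cr^{2}\log(R_{i}^{2}/\tau)$ on $B_{i}$, which gives the bound on the averages.

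Outside the balls $B(p_{i},\eta_{0}/2)$ the function $W$ is bounded. On $B(p_{i},\eta_{0})$ we have $\rho^{2}=\tau$ and $\rho W\leq2r$. For $m=2,3$, the vector field $W^{m}\rho\,\partial_{\rho}$ has divergence at least $\frac12W^{m}$ there. Cutting it off by $\zeta(\tau/\eta_{0}^{2})$ and integrating by parts gives a Hardy inequality, for Lipschitz $v\geq0$:
\begin{equation}\label{eq:Hardy}
\int_{D}W^{m}v\leq C\int_{D}v+Cr\sum_{p_{i}\in D}\int_{B(p_{i},\eta_{0})}W^{m-1}|\partial_{\rho}v|.
\end{equation}

By (\ref{eq:chi}) and the second item, $\chi^{2}=PP'/\tau+O(W^{2})$ on $B_{i}$. Outside $B(p_{i},\eta)$ we have $|P'|\leq C$, and inside it $PP'/\tau=\mu_{i}+O(\gamma_{i}^{2}\eta^{-2})$. Hence $|\sigma'-\chi^{2}|\leq CW^{2}$. (On the first part of the path both terms are bounded.) By Stokes' theorem $\sigma'-\chi^{2}$ has integral zero over each cell. So the third item follows from (\ref{eq:Hardy}), with $m=2$ and $v=|f-f_{D}|$, and the Poincar\'e inequality.

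Finally, on $B(p_{i},\eta_{0})$ we have $P/\tau\geq C^{-1}W^{2}$. By (\ref{eq:chi}) it follows that $W^{2}(\partial_{\rho}f)^{2}\leq C\,df\wedge d^{c}f\wedge\chi$ there. The fourth item follows from (\ref{eq:Hardy}), with $m=3$ and $v=f^{2}$, and the Cauchy--Schwarz inequality, since $W\geq1$.

\section{A priori estimates}

Let us say that $\omega$ is {\it close} (to $\Omega$) if, at every point,
\begin{equation}\label{eq:close}
|H|+|\bout|\leq r^{3/4},\qquad |d\bout|\leq r^{1/4},\qquad |\bin|\leq r/\sqrt\ell.
\end{equation}
Put $\Theta=H+d\bout$, so that a close form has $|\Theta|\leq2r^{1/4}$. The decomposition of Section 2 becomes
\begin{equation}\label{eq:decomp}
\omega=\Omega+dd^{c}\Phi+\Theta+d\bin,\qquad (\Theta+d\bin)\wedge\Omega=c.
\end{equation}
We write $\Phi=\psi_{\eta}+\phi$ and fix the additive constant by $\int\phi=0$.

\begin{prop}
Let $r$ be small and let $\omega$ be a close solution of $\omega^{2}=\sigma'$, with $\sigma'$ on the path. Then
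\begin{equation}\label{eq:exp}
\int e^{q\phi}\leq e^{Cr|q|}\qquad\mbox{for all } |q|\leq4A,
\end{equation}
and the conclusions of Lemma 2 hold. In particular all the inequalities in (\ref{eq:close}) are strict.
\end{prop}

We follow the plan of Yau's zero-order estimate. Put $\Sigma=\omega+\chi$, a closed form. Then
$$ \sigma'-\chi^{2}=(dd^{c}\phi+\Theta+d\bin)\wedge\Sigma,\qquad \Sigma-2\Omega=d(2d^{c}\psi_{\eta}+d^{c}\phi+\bin)+\Theta. $$
Also $\Theta^{2}=H^{2}+d(\bout\wedge(H+\Theta))$. Using the second identity in (\ref{eq:decomp}) we find
\begin{equation}\label{eq:phi}
dd^{c}\phi\wedge\Sigma=(\sigma'-\chi^{2})-(2c+H^{2})-d\left(\bin\wedge\Sigma^{1,1}+Z\right),
\end{equation}
where
$$ Z=\bin\wedge(\chi^{\perp}-2\Omega)+\Theta\wedge(2d^{c}\psi_{\eta}+d^{c}\phi+\bin)+\bout\wedge(H+\Theta). $$
By (\ref{eq:close}) and Lemma 3, $|Z|\leq CrW+Cr^{1/4}|d\phi|$. By (\ref{eq:H}) the function $2c+H^{2}$ has integral zero and is $O(r^{3/2})$. So its integral against any function $f$ is bounded by $Cr\int|df|$.

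For $0<|q|\leq4A$ let $E=\int e^{q\phi}\,d\phi\wedge d^{c}\phi\wedge\Sigma$. Since $\Sigma\geq\chi\geq\epsilon\Omega$ we have $\int e^{q\phi}|d\phi|^{2}\leq CE$. Multiply (\ref{eq:phi}) by $e^{q\phi}$, integrate by parts and divide by $q$. By the third item of Lemma 3,
$$ E\leq\int e^{q\phi}\left(CrW|d\phi|+Cr^{1/4}|d\phi|^{2}+|d\phi\wedge\bin\wedge\Sigma^{1,1}|\right). $$
We apply (\ref{eq:CS}) to the last term, noting that $\Sigma\wedge\Omega\leq u+CW^{2}$. For small $r$ this gives
$$ E\leq Cr^{2}\int e^{q\phi}W^{2}+\frac{Cr^{2}}{\ell}\int e^{q\phi}u. $$
Now $u=c+\chi\wedge\Omega+\frac18\Delta\phi$, so $\int e^{q\phi}u\leq C\int e^{q\phi}W^{2}+C|q|E$. As $r^{2}|q|\leq4M$ and $\ell$ is large, we obtain $E\leq Cr^{2}\int e^{q\phi}W^{2}$. For any $t>0$ we have $W^{2}\leq tW^{3}+t^{-2}$. So the fourth item of Lemma 3, with $f=e^{q\phi/2}$, gives
$$ E\leq Cr^{2}(t+t^{-2})\int e^{q\phi}+Ct\,r^{4}q^{2}E. $$
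Taking $t$ small, depending on $M$ but not on $r$, we conclude that
\begin{equation}\label{eq:grad}
\int e^{q\phi}|d\phi|^{2}\leq Cr^{2}\int e^{q\phi}.
\end{equation}

If $f$ has mean $m$, expanding $\int f^{4}$ shows that $\Vert f\Vert_{L^{4}}^{2}\leq m^{2}+4\Vert f-m\Vert_{L^{4}}^{2}$. So the Sobolev inequality holds in the form $\Vert f\Vert^{2}_{L^{4}}\leq\Vert f\Vert^{2}_{L^{2}}+C\Vert df\Vert^{2}_{L^{2}}$. Put $\Lambda(q)=|q|^{-1}\log\int e^{q\phi}$. Then (\ref{eq:grad}) gives
$$ \Lambda(2q)\leq\Lambda(q)+r\,\frac{\log(1+Cq^{2}r^{2})}{|q|r}. $$
We have $\Lambda(q)\rightarrow0$ as $q\rightarrow0$, because $\int\phi=0$. The sum of $y^{-1}\log(1+Cy^{2})$ over any geometric progression of ratio $2$ is bounded by a constant. Hence $\Lambda(q)\leq Cr$, which is (\ref{eq:exp}).

Take $q=\pm r^{-2}$ in (\ref{eq:exp}). By Jensen's inequality the average of $|\phi|$ over a ball of radius at least $r$ is at most $Cr+Cr^{2}\ell$, which is $O(r)$. By the second item of Lemma 3 the same holds for $\Phi$. So Lemma 2 applies, and for small $r$ its bounds are stronger than (\ref{eq:close}). This completes the proof of Proposition 1.

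\begin{prop}
Let $r$ be small and fixed. Close solutions of $\omega^{2}=\sigma'$, with $\sigma'$ on the path, satisfy
\begin{enumerate}
\item $C^{\infty}$ bounds on $X$, so long as $\eta$ is bounded away from zero;
\item $C^{\infty}$ bounds on compact subsets of $X\setminus S$, independent of $\eta$.
\end{enumerate}
Each of these bounds depends on $\sigma$ through finitely many derivatives.
\end{prop}

We start from the second-order inequality of Tosatti, Weinkove and Yau \cite[Section 3]{TWY}. For any compatible $\omega$ with $\omega^{2}=\sigma'$ it gives, pointwise,
\begin{equation}\label{eq:TWY}
dd^{c}\log u\wedge\omega\ \geq\ -Cu-C\,(1+|\Delta\log\sigma'|)\,\frac{\sigma'}{u},
\end{equation}
with $C$ depending only on $\Omega$ and $J$. Note that $u\geq\sqrt{\sigma'}$. We have no pointwise control of $d\bin$, so we use an integral estimate with an exponential weight, a device familiar from \cite{Ch}, in place of the maximum principle.

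Let $\psi^{*}=0$ in the first case and $\psi^{*}=(1+\epsilon)\psi_{0}$ in the second. Put $\Psi=\Phi-\psi^{*}$ and $w=\log u-A\Psi$. By Lemma 3 we have $\Omega+dd^{c}\psi^{*}+\Theta\geq\frac\epsilon2\Omega$. So (\ref{eq:decomp}) gives $dd^{c}\Psi\wedge\omega\leq\sigma'-\frac\epsilon2u-d\bin\wedge\omega$. Since $A=Mr^{-2}$ is large,
$$ dd^{c}w\wedge\omega\ \geq\ \frac{\epsilon A}{4}\,u+A\,d\bin\wedge\omega-b,\qquad b=A\sigma'+C(1+|\Delta\log\sigma'|)\sqrt{\sigma'}. $$
Multiply by $e^{4w}$ and integrate by parts. In the second case $e^{4w}$ vanishes to order at least $60$ on $S$, by (\ref{eq:M}), so there are no boundary terms. We get
$$ 4\int e^{4w}dw\wedge d^{c}w\wedge\omega+\frac{\epsilon A}{4}\int e^{4w}u\ \leq\ 4A\int e^{4w}|dw\wedge\bin\wedge\omega|+\int e^{4w}b. $$
By (\ref{eq:CS}), the first term on the right is at most the first term on the left plus $CA^{2}\sup|\bin|^{2}\int e^{4w}u$. This is where the logarithm is needed: by (\ref{eq:close}), $A^{2}\sup|\bin|^{2}\leq AM/\ell$. For small $r$ it follows that $\int e^{4w}u\leq\int e^{4w}b$. Since $e^{4w}=u^{4}e^{-4A\Psi}$, H\"older's inequality gives
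\begin{equation}\label{eq:L5}
\int u^{5}e^{-4A\Psi}\leq\int b^{5}e^{-4A\Psi}.
\end{equation}

From here on $r$ is fixed, and constants may depend on $r$ and on derivatives of $\sigma$. In the first case $b$ and $\psi_{\eta}$ are bounded, so (\ref{eq:exp}) bounds the right side of (\ref{eq:L5}). In the second case we have $\sigma'\geq\delta$ and $|\nabla^{j}\sigma'|\leq C_{j}\rho^{-4-j}$, uniformly in $\eta$, so $b\leq C\rho^{-12}$. Also $\Psi\geq\phi-\epsilon\psi_{0}$, so $e^{-4A\Psi}\leq C\rho^{60}e^{-4A\phi}$ by (\ref{eq:M}). Again (\ref{eq:exp}) bounds the right side of (\ref{eq:L5}). Next, $\Phi$ is bounded above, since $\Delta\Phi\geq-8$ and $\Phi$ is bounded in $L^{1}$. Thus $u$ is bounded in $L^{5}$: on $X$ in the first case, and locally on $X\setminus S$ in the second.

The rest of the argument is local. Consider a ball on which $u$ is bounded in $L^{5}$ and $\sigma'$ has bounded derivatives. There (\ref{eq:TWY}) gives $dd^{c}\log u\wedge\omega\geq-Cu$, and $\omega\geq(Cu)^{-1}\Omega$. Multiply the first inequality by $f^{2}u^{m-1}$, where $f$ is a cut-off function and $m\geq5$, and integrate by parts. This gives
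$$ \int f^{2}u^{m-2}|d\log u|^{2}\leq C\int(f^{2}+|df|^{2})\,u^{m}, $$
and then by the Sobolev inequality
$$ \left(\int f^{4}u^{2m-4}\right)^{1/2}\leq Cm^{2}\int(f^{2}+|df|^{2})\,u^{m}. $$
Take $m_{j}=4+2^{j}$, so that $m_{0}=5$ and $m_{j+1}=2m_{j}-4$. Let $I_{j}$ be the integral of $u^{m_{j}}$ over the usual shrinking sequence of balls. Then $I_{j+1}\leq C^{j+1}I_{j}^{2}$, so $u\leq CI_{0}$ on the half-sized ball.

Now $u$ is bounded in $L^{1}(X)$ and locally in $L^{\infty}$. So $\Phi$ and $\beta$, which are obtained from $u$ by pseudodifferential operators of order $-2$, are locally bounded in $C^{1,\alpha}$. The function $\Phi$ solves the scalar Monge--Amp\`ere equation
$$ \left((\Omega+H+d\beta)^{1,1}+(dd^{c}\Phi)^{1,1}\right)^{2}=\sigma'. $$
We use the interior estimate of \cite[Theorems 1.1 and 1.2]{TWWY}. For such an equation on an almost-complex manifold, it bounds the $C^{2,\alpha'}$ norm of the solution, for some $\alpha'>0$, in terms of bounds on $\Phi$ and $\Delta\Phi$ and H\"older bounds on the background form and on $\log\sigma'$. Then $u$ is locally bounded in $C^{\alpha'}$ and $d\beta$ in $C^{1,\alpha'}$, and the Schauder estimates give a $C^{3,\alpha'}$ bound on $\Phi$. Repeating this proves Proposition 2.

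\

We can now prove Theorem 2. Consider the set of points of the path for which $\omega^{2}=\sigma'$ has a close solution with $[\omega]\in{\cal H}^{+}$. It contains the initial point, where $\omega=\Omega$. It is closed, by the first part of Proposition 2. It is also open: solutions with class in ${\cal H}^{+}$ persist and vary continuously by \cite[Proposition 1]{D}, and the inequalities (\ref{eq:close}) are strict by our Proposition 1. So for each $\eta\in(0,\eta_{0}]$ there is a close solution $\omega_{\eta}$ with $\omega_{\eta}^{2}=\sigma_{\eta}$. Its class is $[\Omega+H]$, where $|H|\leq Cr$, and $H=0$ if $b^{2}_{+}=1$. This gives the first item of the theorem, and the second part of Proposition 2 gives the second.

A subsequence therefore converges smoothly on $X\setminus S$ to a closed, non-negative $(1,1)$-form $\omega$ with $\omega^{2}=\sigma$. Such a form is strictly positive. By Lemma 1 we have $\int_{B(p_{i},t)}|\omega_{\eta}|\leq Ct^{2}$, uniformly in $\eta$. So the convergence also holds in $L^{1}(X)$, and $\omega$ is closed as a current on $X$. This finishes the proof of Theorem 2, and hence of Theorem 1.

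\section{Discussion}

\subsection{Complex-symplectic structures}

Question 3 of \cite{D} has two parts. The part about triples of forms is settled in \cite{O2}. The other asks whether a compact $4$-manifold with a positive pair of closed $2$-forms has a complex-symplectic structure, that is, closed forms $\omega,\theta$ with $\omega\wedge\theta=0$ and $\omega^{2}=\theta^{2}>0$. Theorem 1 gives such a structure away from a finite set, keeping one of the two given forms.

\begin{cor}
Let $\theta_{1},\theta_{2}$ be closed $2$-forms on a compact oriented $4$-manifold $X$, spanning a positive $2$-plane for the wedge product at each point. Then there are a finite set $S$ and an integrable complex structure on $X\setminus S$ for which $\theta_{2}$ is the real part of a holomorphic symplectic form.
\end{cor}

The orthogonal complement of $\langle\theta_{1},\theta_{2}\rangle$ has signature $(1,3)$. It contains a smooth form $F$ with $F^{2}>0$, because a maximal positive subbundle of $\Lambda^{2}$ is orientable. The plane $\langle\theta_{2},F\rangle$ is the bundle of anti-invariant forms for a pair of almost-complex structures $\pm J$, and $\theta_{1}$ tames one of them. Apply Theorem 1 to this structure, with $\sigma=\theta_{2}^{2}$. The solution has $\omega\wedge\theta_{2}=0$ and $\omega^{2}=\theta_{2}^{2}$. So $\theta_{2}+i\omega$ is closed and has square zero, and it defines the required complex structure.

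\subsection{What is not proved}

We have not proved Donaldson's conjecture, and our argument cannot dispense with $S$. The points absorb the volume $\int(\Omega^{2}-\sigma)$, and their even distribution is what keeps $\omega$ close to $\Omega$ in the sense of (\ref{eq:close}). For the same reason Corollary 1 does not answer the question about pairs, since we have no means of extending the complex structure over $S$. Lemma 1 holds for any compatible form with class in ${\cal H}^{+}$, but in general it only shows that $\beta$ is bounded, while Proposition 2 needs $\beta$ to be small.

The number of points that we use depends on $J$ and on the oscillation of $\log\sigma$. A natural step between Theorem 1 and the conjecture is therefore the following.

\begin{question}
In Theorem 1, can $S$ be taken to be a single point?
\end{question}

\begin{thebibliography}{99}

\bibitem{BFV} E. Buzano, A. Fino and L. Vezzoni, {\em The Calabi--Yau equation on the Kodaira--Thurston manifold, viewed as an $S^{1}$-bundle over a 3-torus}, J. Differential Geom. 101 (2015).

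\bibitem{Ch} P. Cherrier, {\em \'Equations de Monge--Amp\`ere sur les vari\'et\'es hermitiennes compactes}, Bull. Sci. Math. 111 (1987).

\bibitem{De} J.-P. Demailly, {\em A numerical criterion for very ample line bundles}, J. Differential Geom. 37 (1993).

\bibitem{D2} S. K. Donaldson, {\em The approximation of instantons}, Geom. Funct. Anal. 3 (1993).

\bibitem{D} S. K. Donaldson, {\em Two-forms on four-manifolds and elliptic equations}, in: Inspired by S. S. Chern, World Scientific, 2006.

\bibitem{GP} B. Guo and D. H. Phong, {\em Auxiliary Monge--Amp\`ere equations in geometric analysis}, arXiv:2210.13308.

\bibitem{O1} OpenAI, {\em Taming implies compatibility on four-manifolds}, preprint (2026), github.com/openai/math.

\bibitem{O2} OpenAI, {\em Deforming hypersymplectic four-manifolds to hyperk\"ahler triples}, preprint (2026), github.com/openai/math.

\bibitem{T} C. H. Taubes, {\em The existence of anti-self-dual conformal structures}, J. Differential Geom. 36 (1992).

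\bibitem{TWWY} V. Tosatti, Y. Wang, B. Weinkove and X. Yang, {\em $C^{2,\alpha}$ estimates for nonlinear elliptic equations in complex and almost complex geometry}, Calc. Var. Partial Differential Equations 54 (2015).

\bibitem{TW} V. Tosatti and B. Weinkove, {\em The Calabi--Yau equation on the Kodaira--Thurston manifold}, J. Inst. Math. Jussieu 10 (2011).

\bibitem{TWY} V. Tosatti, B. Weinkove and S.-T. Yau, {\em Taming symplectic forms and the Calabi--Yau equation}, Proc. London Math. Soc. 97 (2008).

\bibitem{WZZZ} K. Wang, Z. Zhang, T. Zheng and P. Zhu, {\em On a generalized Monge--Amp\`ere equation on closed almost K\"ahler surfaces}, arXiv:2412.18361.

\bibitem{W} B. Weinkove, {\em The Calabi--Yau equation on almost-K\"ahler four-manifolds}, J. Differential Geom. 76 (2007).

\bibitem{Y} S.-T. Yau, {\em On the Ricci curvature of a compact K\"ahler manifold and the complex Monge--Amp\`ere equation, I}, Comm. Pure Appl. Math. 31 (1978).

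\end{thebibliography}

\end{document}
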